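\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbb E}\newcommand{\bL}{\mathbb L}
\newcommand{\cS}{\mathcal S}\newcommand{\hS}{\widehat{\mathcal S}}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cG}{\mathcal G}
\newcommand{\fB}{\mathfrak B}\newcommand{\fC}{\mathfrak C}\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fa}{\mathfrak a}\newcommand{\fh}{\mathfrak h}
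\newcommand{\rR}{\mathrm R}\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\RE}{Re}\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Ein}{Ein}

\begin{document}

\title[Isolation of automorphic spectrum]{Isolation of automorphic spectrum: the optimal hypothesis, and spectral multipliers for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the necessary and sufficient condition under which a representation of a reductive group over a number field can be separated from the Eisenstein spectrum by a Schwartz test function. It is strictly weaker than the non-CAP hypothesis of Beuzart-Plessis, Liu, Zhang and Zhu. For $\GL_n$, we prove that a function of the cuspidal support comes from a multiplier of the adelic Schwartz algebra if and only if it is holomorphic of moderate growth. In particular, the projection onto any set of cuspidal data, such as the whole cuspidal spectrum, is given by a multiplier.
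\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Isolation of one representation}

Let $G$ be a connected reductive group over a number field $F$ with ad\`ele ring $\A$. Fix a unitary automorphic character $\omega$ of the maximal split central torus $Z$, and an open subgroup $K=\prod_vK_v$ of a good maximal compact subgroup of $G(\A^\infty)$. Put
\[
\cS_K\coloneqq\cS(G_\infty)\otimes C_c^\infty(K\backslash G(\A^\infty)/K),\qquad L^2\coloneqq L^2(G(F)\backslash G(\A)/K,\omega).
\]
Here $\cS(G_\infty)$ consists of the smooth functions on $G_\infty=G(F\otimes_\Q\mathbb R)$ whose images under all algebraic differential operators are bounded. The convolution algebra $\cS_K$ acts on $L^2$ by the right regular representation $\rR$. A \emph{multiplier} of an algebra is a linear operator commuting with left and right multiplications.

We call an irreducible admissible representation $\pi$ of $G(\A)$ \emph{Eisenstein} if it is a subquotient of $\mathrm I_P^G(\sigma)$, for a proper parabolic subgroup $P$ and a cuspidal automorphic representation $\sigma$ of its Levi quotient, not necessarily unitary. We call $\pi$ \emph{CAP} if this holds locally at almost all places.

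Beuzart-Plessis, Liu, Zhang and Zhu \cite[Theorem 1.1]{BPLZZ} proved the following for $\pi$ not CAP. There is a multiplier of $\cS_K$ that does not change the action of test functions on $\pi$, and forces their image in $L^2$ into the cuspidal representations nearly equivalent to $\pi$. Their proof develops an idea of Lindenstrauss and Venkatesh \cite{LV}. The theorem has an analogue over function fields \cite{CX}, under the same hypothesis, and is a key input to the Gan--Gross--Prasad conjecture for unitary groups \cite{BPLZZ,BPCZ}. Our first result gives the exact condition for isolation.

\begin{theorem}\label{th:one}
Let $\pi$ be an irreducible admissible representation of $G(\A)$ with $\pi^K\neq0$, on which $Z(\A)$ acts by $\omega$. The following are equivalent.
\begin{enumerate}
\item $\pi$ is not Eisenstein.
\item There is $f\in\cS_K$ with $\rR(f)L^2\subseteq L^2_\cusp$ and $\pi(f)\neq0$.
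\item For every $f\in\cS_K$ there is $f'\in\cS_K$ such that $\pi(f')=\pi(f)$ and $\rR(f')L^2$ lies in the $\pi$-isotypic subspace of $L^2_\cusp$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The theorem covers new representations. Every classical Saito--Kurokawa lift of level one is CAP but not Eisenstein (Example \ref{ex:yes}).
\item Condition (1) can fail for cuspidal $\pi$ (Example \ref{ex:no}), so there is no unconditional isolation theorem.
\item The image in (3) is isotypic rather than nearly isotypic. On the other hand, we do not assert that $f\mapsto f'$ is a multiplier. The multipliers of \cite{BPLZZ} see only infinitesimal characters and Satake parameters, and these do not suffice here.
\end{enumerate}
\end{remark}

\subsection{Isolation of arbitrary parts of the spectrum of $\GL_n$}

Now let $G=\GL_n$ and $K\subseteq\GL_n(\widehat O_F)$. By \cite[Theorem 1.3]{BPLZZ}, a multiplier can annihilate all cuspidal components of $L^2$ but one, while acting by $1$ on one chosen representation. One would like to keep the surviving component intact, and to keep infinitely many components at once. We show that both are possible if compact support at the finite places is relaxed to rapid decay.

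For $g\in G(\A^\infty)$ put $\|g\|\coloneqq\prod_v\max_{i,j}\{|g_{ij}|_v,|(g^{-1})_{ij}|_v\}$. The \emph{adelic Schwartz algebra} $\hS_K$ consists of the bi-$K$-invariant maps $f\colon G(\A^\infty)\to\cS(G_\infty)$ such that
\begin{equation}\label{eq:seminorm}
q_R(f)\coloneqq\int_{G(\A^\infty)}q(f(g))\,\|g\|^R\,dg<\infty
\end{equation}
for all $R\geq0$ and all continuous seminorms $q$ on $\cS(G_\infty)$. It is a Fr\'echet algebra in which $\cS_K$ is dense.

A cuspidal automorphic representation $\sigma$ of $\GL_m(\A)$ is \emph{normalized} if its central character is trivial on the diagonal $\mathbb R_{>0}\subseteq(F\otimes_\Q\mathbb R)^\times$. Let $\fB$ be the set of unordered formal sums
\[
\Pi=\sigma_1|\det|^{z_1}\boxplus\cdots\boxplus\sigma_r|\det|^{z_r}\qquad(\sigma_i\text{ normalized},\ z_i\in\C)
\]
of total degree $n$ such that the induced representation $I(\Pi)$, formed in any order, has nonzero $K$-invariants. This condition does not depend on the $z_i$. Write $\alpha_\Pi$ for the infinitesimal character of $I(\Pi)$.

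A function $\phi\colon\fB\to\C$ is \emph{holomorphic of moderate growth} if it is entire in $(z_i)$ for every choice of $(\sigma_i)$, and if for every $R$ there is $N$ such that
\[
|\phi(\Pi)|\leq(2+\|\alpha_\Pi\|)^N\quad\text{for all $\Pi\in\fB$ with }\max_i|\RE z_i|\leq R.
\]

\begin{theorem}\label{th:main}
For a function $\phi\colon\fB\to\C$, the following are equivalent.
\begin{enumerate}
\item $\phi$ is holomorphic of moderate growth.
\item There is a multiplier $\mu\star$ of $\hS_K$ such that $I(\Pi)(\mu\star f)=\phi(\Pi)\cdot I(\Pi)(f)$ for all $\Pi\in\fB$ and $f\in\hS_K$.
\end{enumerate}
\end{theorem}

This is a global counterpart of Bernstein's description of the center of a $p$-adic group \cite{Ber}. Characteristic functions of unions of components of $\fB$ give the following.

\begin{corollary}\label{co:projector}
Let $\mathfrak X$ be any set of cuspidal data of $\GL_n$, and $p_{\mathfrak X}$ the orthogonal projection of $L^2$ onto the sum of the corresponding components. There is a multiplier $\mu\star$ of $\hS_K$ such that
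\[
\rR(\mu\star f)=p_{\mathfrak X}\circ\rR(f)\qquad\text{for all }f\in\hS_K.
\]
In particular, a single multiplier annihilates the entire non-cuspidal spectrum and preserves the action of every test function on every cusp form.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item Yang \cite{Yang} has decomposed the $C^*$-algebra generated by $\rR$ for $\GL_n$ according to spectral data. That gives projections at the $C^*$-level, but no test functions of rapid decay.
\item Our multipliers use Hecke operators at all primes, and the Bernstein center at finitely many. We do not know whether Corollary \ref{co:projector} holds for $\cS_K$ itself.
\item The corollary is false for $\mathrm{PGSp}_4$, by Example \ref{ex:no}. We do not obtain a substitute for Theorem \ref{th:main} for general groups.
\end{enumerate}
\end{remark}

\subsection{Strategy of proofs}

Section \ref{s:2} proves Theorem \ref{th:one}. By \cite{BPLZZ}, only finitely many cuspidal components matter. To annihilate one of them, we apply the Cayley--Hamilton theorem to a non-central element of the Hecke algebra. The coefficients of its characteristic polynomial are supplied by archimedean multipliers.

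Theorem \ref{th:main} needs a different method, since infinitely many components must be separated with polynomial bounds. In Section \ref{s:3} we introduce a class of multipliers that is closed under suitable integrals and infinite sums. Section \ref{s:4} studies a product $L(\Pi,\tau)$ of two Rankin--Selberg $L$-functions, which has a pole when the cuspidal representation $\tau$ is a summand of $\Pi$. Its archimedean gamma factor depends only on infinitesimal characters.

In Section \ref{s:5}, the approximate functional equation turns $L(\Pi,\tau)$ into a family of multipliers. We take a residue in $\tau$, divide by the $L$-function of the summand so found, and repeat. For a function $\Psi$ of $r$ cuspidal representations, this yields the multiplier
\begin{equation}\label{eq:shuffle}
\Pi\longmapsto\sum_{\Pi=\tau_1\boxplus\cdots\boxplus\tau_r}\Psi(\tau_1,\dots,\tau_r)\prod_{i<j}L(\tau_j,\tau_i),
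\end{equation}
where the sum is over orderings. Sums of this shape are familiar from the shuffle algebras of \cite{KSV}. Each product in \eqref{eq:shuffle} has zeros, but the one that orders the summands by real part is bounded below. Skoda's division theorem then shows that every $\phi$ has the form \eqref{eq:shuffle}.

\subsection{Notation and conventions}

\begin{itemize}
\item Parabolic induction is normalized. Archimedean admissible representations are taken in the sense of Casselman--Wallach.
\item $\fh^*$ is the real span of the weight lattice of $G\otimes_\Q\C$, and $W$ is the Weyl group. Infinitesimal characters are $W$-orbits in $\fh_\C^*$.
\item $e_K$ is the idempotent attached to $K$, and $q_v$ is the residue cardinality at a prime $v$.
\item We write $\br x\coloneqq2+\|x\|$, and $\int_{(c)}$ for the upward integral over the line with real part $c$.
\item All constants may depend on $F$, $G$ and $K$.
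\end{itemize}

\section{Isolation of one representation}\label{s:2}

We first recall what we need from \cite{BPLZZ}, then treat a single cuspidal component, and then prove Theorem \ref{th:one}. The last subsection contains the two examples.

\subsection{Recollections}

We have the decomposition $L^2=\widehat\bigoplus L^2_{(M,\sigma)}$ over cuspidal data \cite[II.2.4]{MW95}, where $\sigma$ is unitary and $Z(\A)$ acts on it by $\omega$. Given $(M,\sigma)$, let $\fa^*_{M,\C}$ be the space of unramified twists trivial on $Z(\A)$, and put $I_s\coloneqq\mathrm I_P^G(\sigma_s)$ for $s\in\fa^*_{M,\C}$. The real space $\fa_M^*$ is contained in $\fh^*$, and the infinitesimal character of $I_s$ is $W(\alpha_\sigma+s)$ for some $\alpha_\sigma\in\fh^*_\C$.

Let $\pi$ be as in Theorem \ref{th:one}, with infinitesimal character $W\alpha_\pi$. By \cite[Remark 2.9(3), Theorem 2.13, Lemma 3.13, Proposition 3.15]{BPLZZ}, there is a $W$-invariant entire function $\mu_0$ with $\mu_0(\alpha_\pi)\neq0$ and the following properties.
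\begin{itemize}
\item[(a)] Let $c$ be a $W$-invariant entire function of polynomial growth on vertical strips. Then $c\mu_0$ defines a multiplier of $\cS_K$, which multiplies the action on every irreducible admissible representation by the value of $c\mu_0$ at its infinitesimal character.
\item[(b)] There is a finite set $\mathfrak D$ of cuspidal data such that $\rR(\mu_0\star f)$ annihilates $L^2_{(M,\sigma)}$ for all $f\in\cS_K$ and all $(M,\sigma)\notin\mathfrak D$.
\end{itemize}
The rule in (a) also holds for $I_s$. For imaginary $s$ this follows from semisimplicity, and in general from analytic continuation.

\subsection{Annihilation of one component}

\begin{lemma}\label{le:kill}
Let $(M,\sigma)$ be a cuspidal datum and $f\in\cS_K$.
\begin{enumerate}
\item If $I_s(f)=0$ for all $s$, then $\rR(f)$ annihilates $L^2_{(M,\sigma)}$.
\item If $M\neq G$ and $\rR(f)L^2\subseteq L^2_\cusp$, then $I_s(f)=0$ for all $s$.
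\end{enumerate}
Both assertions also hold for $f$ of rapid decay at the finite places, as in \eqref{eq:seminorm}.
\end{lemma}

\begin{proof}
(1) The component is the closed span of the pseudo-Eisenstein series $E(\Phi)$, where $\Phi_s$ lies in a finite sum of copies of $I_s$. The series of absolute values defining $E(\Phi)$ has moderate growth. Hence $\rR(f)E(\Phi)$ is the series attached to $s\mapsto I_s(f)\Phi_s$, which is zero.

(2) The operator $\rR(f)$ preserves $(L^2_\cusp)^\perp$, so it annihilates this space. Thus its adjoint $\rR(f^*)$ has cuspidal image. Let $\theta\in L^2$ be smooth and compactly supported modulo $Z(\A)G(F)$. Then $\rR(f^*)\theta$ is cuspidal and integrable against functions of moderate growth. By unfolding, it is orthogonal to every absolutely convergent Eisenstein series $E(\varphi,s)$ with $\varphi\in I_s$. Therefore
\[
E(I_s(f)\varphi,s)=\rR(f)E(\varphi,s)=0.
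\]
For generic $s$ in the domain of convergence, $E(\cdot,s)$ is injective, by the formula for its constant term along $P$. So $I_s(f)=0$ for such $s$, and for all $s$ by analytic continuation.
\end{proof}

\begin{proposition}\label{pr:CH}
Suppose that $\pi$ is not a subquotient of any $I_s$. Then there is $f\in\cS_K$ with $\pi(f)\neq0$ and $I_s(f)=0$ for all $s$.
\end{proposition}

\begin{proof}
Let $e$ be the product of $e_K$ and the idempotent of a $K_\infty$-type of $\pi$, where $K_\infty\subseteq G_\infty$ is maximal compact. Let $\mathcal H$ be the usual global Hecke algebra, whose archimedean factor consists of distributions supported on $K_\infty$. In the compact picture, $V\coloneqq eI_s$ is finite dimensional and independent of $s$.

Choose a real linear projection $l\colon\fh^*\to\fa_M^*$, and put $s(\alpha)\coloneqq l(\alpha-\alpha_\sigma)$. By hypothesis, the simple $e\mathcal He$-module $e\pi$ is not a composition factor of any of the modules $eI_{s(w\alpha_\pi)}$ with $w\in W$. By the Jacobson density theorem, some $h\in e\mathcal He$ acts as the identity on $e\pi$ and as zero on all these composition factors. Define
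\[
Q_\alpha(X)\coloneqq\prod_{w\in W}\det\bigl(X-I_{s(w\alpha)}(h)\,\big|\,V\bigr)=\sum_kc_k(\alpha)X^k.
\]
The matrix entries of $I_s(h)$ are sums of polynomials times exponentials of real linear forms in $s$. So each $c_k$ is entire, $W$-invariant, and of polynomial growth on vertical strips.

Take $f_0\in e*\cS_K*e$ with $\pi(f_0)\neq0$, and put
\[
f\coloneqq\sum_k(c_k\mu_0)\star(h^k*f_0).
\]
Since $s(\alpha_\sigma+s)=s$, the characteristic polynomial of $I_s(h)$ on $V$ divides $Q_{\alpha_\sigma+s}$. By the Cayley--Hamilton theorem,
\[
I_s(f)=\mu_0(\alpha_\sigma+s)\,Q_{\alpha_\sigma+s}(I_s(h))\,I_s(f_0)=0.
\]
On the other hand, $Q_{\alpha_\pi}$ is a power of $X$ by the choice of $h$. Hence $\pi(f)=\mu_0(\alpha_\pi)\pi(f_0)\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:one}}

The implication (3)$\Rightarrow$(2) is clear. If $\pi$ is Eisenstein, then it is a subquotient of some $I_s$ with $M\neq G$. So (2)$\Rightarrow$(1) follows from Lemma \ref{le:kill}(2).

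Assume (1). Let $J\subseteq\cS_K$ be the two-sided ideal of functions that annihilate every component of $L^2$ other than the $\pi$-isotypic cuspidal one. Take $f_0\in\mu_0\star\cS_K$ with $\pi(f_0)\neq0$. Apply Proposition \ref{pr:CH} to each member of $\mathfrak D$ other than $(G,\pi)$, to get functions $f_1,\dots,f_r$. By (b) and Lemma \ref{le:kill}(1),
\[
f_0*\cS_K*f_1*\cdots*\cS_K*f_r\subseteq J.
\]
Since $\pi(\cS_K)$ contains all bi-$K_\infty$-finite operators of finite rank on $\pi^K$, the ideal $\pi(J)$ is nonzero, and then it contains all these operators.

It remains to remove the finiteness condition. Write $\pi^K=\pi_\infty\otimes U$, with $U$ finite dimensional, and put $E\coloneqq\cS(G_\infty)/\ker\pi_\infty$. Then $\pi(\cS_K)=E\otimes\operatorname{End}(U)$. As $\pi(J)$ is an ideal, it suffices to prove $E\otimes1\subseteq\pi(J)$.

Choose a finite dimensional space $H$ of bi-$K$-invariant functions such that
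\[
J'\coloneqq\{f\in J\cap(\cS(G_\infty)\otimes H)\mid\pi(f)\in E\otimes1\}
\]
has nonzero image in $E$. The space $J'$ is closed in $\cS(G_\infty)\otimes H$ and stable under $G_\infty\times G_\infty$. Thus $J'/(J'\cap\ker\pi)\to E$ is a nonzero continuous injection of smooth Fr\'echet representations of moderate growth. The Harish-Chandra module of $E$ is that of $\pi_\infty\boxtimes\tilde\pi_\infty$, which is irreducible. Such a globalization is unique by the Casselman--Wallach theorem \cite[Chapter 11]{Wal}, so the injection is onto. This proves (3). \qed

\subsection{Saito--Kurokawa representations}

Let $G=\mathrm{PGSp}_4$ over $\Q$, and let $P$ be the Siegel parabolic subgroup, with Levi quotient $\mathrm{PGL}_2\times\GL_1$.

\begin{example}\label{ex:yes}
Let $\tau$ come from a level one eigenform of weight $2k-2$, with $k$ even. Let $\pi$ be generated by its holomorphic Saito--Kurokawa lift of weight $k$. Then $\pi$ is CAP with respect to $\mathrm I_P^G(\tau\boxtimes|\cdot|^{1/2})$ \cite{PS,Sch}. Its Satake parameters in $\GL_4(\C)$ are those of $\tau\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}$. By the classification theorem of Jacquet and Shalika \cite[II, Theorem 4.4]{JS}, if $\pi$ were Eisenstein, it would be a subquotient of $\mathrm I_P^G(\tau\boxtimes|\cdot|^{\pm1/2})$.

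Now $\pi_\infty$ contains a one dimensional $\mathrm U(2)$-type, which is trivial on $\mathrm{SO}(2)\subseteq\mathrm U(2)\cap P(\mathbb R)$. Frobenius reciprocity would give an $\mathrm{SO}(2)$-fixed vector in the discrete series $\tau_\infty$, which is impossible. So $\pi$ is not Eisenstein.
\end{example}

\begin{example}\label{ex:no}
Let $\tau$ have root number $1$ and $L(\frac12,\tau)=0$. For instance, take $\tau$ attached to the elliptic curve of conductor $389$ and rank two. The Langlands quotient of $\mathrm I_P^G(\tau\boxtimes|\cdot|^{1/2})$ occurs in the cuspidal spectrum (\cite{PS}, \cite[Theorem 3.1]{Sch}). It is Eisenstein. By Lemma \ref{le:kill}(2), it is annihilated by every test function with cuspidal image, even one of rapid decay at the finite places.
\end{example}

\section{Multipliers of the adelic Schwartz algebra}\label{s:3}

From now on $G=\GL_n$. In this section we extend the archimedean multipliers of \cite{BPLZZ} to functions with values in a completed Hecke algebra, and then let them depend on cuspidal parameters.

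\subsection{Tubes and weights}

Let $\Sigma$ be the set of embeddings $F\to\C$. The coordinates $\alpha_x$ on $\fh^*_\C$ are indexed by $x\in\Sigma\times\{1,\dots,n\}$. For $R\geq0$, let $\Omega_R$ be the set of $\alpha$ for which some involution $\vartheta$ of the index set, covering complex conjugation on $\Sigma$, satisfies
\[
\alpha_x-\alpha_{\vartheta x}\in\Z,\qquad|\RE(\alpha_x+\alpha_{\vartheta x})|\leq2R\qquad\text{for all }x.
\]
Put $\Omega\coloneqq\bigcup_R\Omega_R$ and $\Omega'_R\coloneqq\Omega_R\cup\{\alpha\mid\max_x|\RE\alpha_x|\leq R\}$. By the description of generic unitary representations, a normalized cuspidal representation of $\GL_m(\A)$ has infinitesimal character in the set $\Omega_{1/2}$ for $\GL_m$.

Let $\cM$ (resp.\ $\cN$) be the algebra of $W$-invariant entire functions with polynomial growth (resp.\ rapid decay) on every $\Omega'_R$. The involutions above form the set $\theta$ of \cite{BPLZZ}, so these algebras are the $W$-invariants in the spaces $\cM_{\theta\cup\{1\}}$ and $\cN_{\theta\cup\{1\}}$ defined there. We use the following estimate, which is \cite[Proposition 2.24]{BPLZZ} in the form established in its proof. For every continuous seminorm $q$ on $\cS(G_\infty)$ there is $R$ such that, for every $N$, some continuous seminorm $q'$ satisfies
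\begin{equation}\label{eq:source}
q(\nu\star f)\leq q'(f)\sup_{\alpha\in\Omega_R}|\nu(\alpha)|\br\alpha^{-N}\qquad(\nu\in\cN,\ f\in\cS(G_\infty)).
\end{equation}

As in the proof of \cite[Theorem 2.13]{BPLZZ}, we need a positive polynomial. Put $n'\coloneqq n[F:\Q]$, $b\coloneqq4\cdot n'!$, and
\[
\mathsf p(\alpha)\coloneqq\sum_{k=1}^{n'}\Bigl(\sum_x(i\alpha_x)^k\Bigr)^{b/k}.
\]
This is homogeneous of degree $b$. It is positive on the nonzero $\alpha$ for which the multiset $\{i\alpha_x\}$ is stable under complex conjugation. Every point of $\Omega'_R$ lies within $O(R)$ of this closed cone, so $\RE\mathsf p(\alpha)\geq c\br\alpha^b-O_R(1)$ on $\Omega'_R$, for some $c>0$. Hence the functions
\[
\nu_X\coloneqq e^{-\mathsf p/X}\qquad(X\geq1)
\]
lie in $\cN$, are uniformly bounded on each $\Omega'_R$, and tend to $1$ locally uniformly as $X\to\infty$.

The entire function $\Ein(z)\coloneqq\int_0^z(1-e^{-t})t^{-1}dt$ equals $\log z+O(1)$ for $\RE z\geq1$. So $\ell(\alpha)\coloneqq\Ein(\mathsf p(\alpha))/b$ and $\ell_1(u)\coloneqq\Ein(-u^2)/2$ are entire, and
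\begin{equation}\label{eq:log}
\ell(\alpha)=\log\br\alpha+O_R(1)\ \text{ on }\Omega'_R,\qquad\ell_1(u)=\log\br u+O_R(1)\ \text{ for }|\RE u|\leq R.
\end{equation}

\subsection{Symbols}

For a bi-$K$-invariant function $h$ on $G(\A^\infty)$, put $\|h\|_R\coloneqq\int|h(g)|\,\|g\|^Rdg$. These norms are submultiplicative. Let $\fZ$ be the algebra generated by the functions $z*e_K$, with $z$ in the Bernstein center of $G(F_v)$ for some prime $v$. It is central in the Hecke algebra of level $K$. Let $\fZ_R$ be its completion for $\|\cdot\|_R$, and put $\fZ_\infty\coloneqq\bigcap_R\fZ_R$. For $\mu\colon\Omega_R\to\fZ_R$ and $N\in\Z$, put
\[
\|\mu\|_{R,N}\coloneqq\sup_{\alpha\in\Omega_R}\|\mu(\alpha)\|_R\br\alpha^{-N}.
\]

\begin{definition}
A function $\mu\colon\Omega_R\to\fZ_R$ is an \emph{$R$-symbol} if
\begin{itemize}
\item $\|\mu\|_{R,N}<\infty$ for some $N$, and
\item for every $\nu\in\cN$, the product $\nu\mu$ lies in the closure of $\cN\otimes\fZ$ for the topology defined by all $\|\cdot\|_{R,N}$ with $N\in\Z$.
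\end{itemize}
A \emph{symbol} is a function $\Omega\to\fZ_\infty$ that restricts to an $R$-symbol for every $R$.
\end{definition}

\begin{lemma}\label{le:symbol}
\begin{enumerate}
\item The $R$-symbols form an algebra containing $\cM$ and $\fZ_R$.
\item If a sequence of $R$-symbols is bounded for some $\|\cdot\|_{R,N}$ and converges locally uniformly on $\Omega_R$, then its limit is an $R$-symbol.
\item A $W$-invariant entire function that is $O(e^{C\|\alpha\|^2})$ and has polynomial growth on every $\Omega_R$ is a symbol.
\end{enumerate}
\end{lemma}

\begin{proof}
The closure of $\cN\otimes\fZ$ is stable under multiplication by $R$-symbols, and $\cM\cN\subseteq\cN$. This gives (1). In (2), after multiplication by $\nu\in\cN$, the sequence converges for every $\|\cdot\|_{R,N}$. In (3), the product of the function with $\nu_X$ lies in $\cN$, because $b>2$. Now apply (2).
\end{proof}

The algebra $\fZ$ acts on $I(\Pi)^K$ by a character. If the $\RE z_i$ are bounded, then for large $R$ this character is uniformly continuous for $\|\cdot\|_R$, and $\alpha_\Pi\in\Omega_R$. We write $\mu(\Pi)$ for the value of this character on $\mu(\alpha_\Pi)$. For a symbol $\mu$, it is an entire function of $(z_i)$, since $(\nu_1\mu)(\Pi)$ is a locally uniform limit of entire functions.

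\begin{proposition}\label{pr:action}
Every symbol $\mu$ defines a multiplier $\mu\star$ of $\hS_K$ such that
\[
I(\Pi)(\mu\star f)=\mu(\Pi)\cdot I(\Pi)(f)\qquad(\Pi\in\fB,\ f\in\hS_K).
\]
\end{proposition}

\begin{proof}
Choose $R_0$ such that the sum of $\|x\|^{-R_0}$ over double cosets $KxK$ converges. Write an element of $\cN\otimes\fZ$ as a finite sum $\nu=\sum_x\nu^x\otimes\mathbf 1_{KxK}$ with $\nu^x\in\cN$. Then
\[
|\nu^x(\alpha)|\cdot\|\mathbf 1_{KxK}\|_{R_1}\leq\|x\|^{-R_0}\|\nu(\alpha)\|_{R_0+R_1}.
\]
Apply \eqref{eq:source} to each $\nu^x$ and sum over $x$. We find that for every seminorm $q_{R_1}$ in \eqref{eq:seminorm} there is $R$ such that, for every $N$, some $q'$ satisfies
\begin{equation}\label{eq:action}
q_{R_1}(\nu\star f)\leq q'_{R_1}(f)\,\|\nu\|_{R,N}.
\end{equation}
The proposition holds for $\nu$, as in Section \ref{s:2}.

The seminorms $\|\cdot\|_{R,N}$ increase with $R$. By a diagonal argument, $\nu_X\mu$ is therefore a limit of elements of $\cN\otimes\fZ$ for all of them at once. So $(\nu_X\mu)\star f$ is defined by continuity and satisfies \eqref{eq:action}. For each $R$ we have $\|\nu_X\mu-\mu\|_{R,N}\to0$ if $N$ is large. Hence $(\nu_X\mu)\star f$ converges in $\hS_K$ as $X\to\infty$, and we define $\mu\star f$ to be the limit. The required identities pass to the limit.
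\end{proof}

\subsection{Families of symbols}

Let $\fC$ be the set of summands of members of $\fB$, and $\fC_0$ the subset of normalized ones. We write $\tau=\sigma|\det|^u$ for an element of $\fC=\fC_0\times\C$, and put $\br\tau\coloneqq\br{\alpha_\tau}$. The coordinates of $\alpha_\sigma$ sum to zero, so $\br\tau\asymp\br\sigma+|u|$.

Members of $\fC_0$ are unramified wherever $K_v$ is maximal. At the other primes they lie in finitely many Bernstein components. Their analytic conductors are thus bounded by a power of $\br\sigma$. The number of normalized cuspidal representations of analytic conductor at most $Q$ is $Q^{O(1)}$ \cite[Appendix A]{BTZ}. Hence
\begin{equation}\label{eq:count}
\sum_{\sigma\in\fC_0}\br\sigma^{-N}<\infty\qquad\text{for large }N.
\end{equation}

\begin{definition}
The \emph{$R$-tube} in $\Omega\times\fC^k$ is defined by $\alpha\in\Omega_R$ and $|\RE u_i|\leq R$ for all $i$. A \emph{family on $\fC^k$} is a function $\Phi\colon\Omega\times\fC^k\to\fZ_\infty$ that is a symbol in $\alpha$, is entire in $(u_i)$, and satisfies, for every $R$ and some $N=N(R)$,
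\[
\|\Phi(\alpha;\tau_1,\dots,\tau_k)\|_R\leq\bigl(\br\alpha\br{\tau_1}\cdots\br{\tau_k}\bigr)^N\quad\text{on the $R$-tube}.
\]
It is \emph{decreasing} if, for all $R$ and $N$, there is $N'$ such that $\|\Phi\|_R\leq\br\alpha^{N'}\prod_i\br{\tau_i}^{-N}$ on the $R$-tube.
\end{definition}

A family on $\fC^0$ is a symbol. We write $\Phi(\Pi;\tau_1,\dots,\tau_k)$ for the value of a family at $\Pi\in\fB$.

We will integrate $R$-symbols that depend holomorphically on a parameter over vertical lines, and sum them over $\fC_0$. The integrands will always be bounded by a power of $\br\alpha$ times an integrable function. Such integrals and sums are again $R$-symbols. Indeed, by Cauchy's estimates the Riemann sums converge locally uniformly, and Lemma \ref{le:symbol}(2) applies.

\section{Rankin--Selberg $L$-functions}\label{s:4}

This section introduces the $L$-functions that detect summands. We study their gamma factors, bound them from above and below, and deduce a partition of unity.

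\subsection{Definition and functional equation}

Choose a rational prime $p$, unramified in $F$, above which $K$ is maximal. Let $\eta$ be the quadratic character of $F(\sqrt{-p})/F$. It is ramified above $p$ and is the sign character at every real place. Let $\psi$ be the standard additive character of $F\backslash\A$. Fix a finite set $S$ of primes outside which $K$ is maximal and $\eta$, $\psi$ are unramified. For $\sigma,\sigma'\in\fC_0$, put
\[
L_{\sigma,\sigma'}(s)\coloneqq L^S(s,\sigma\times\tilde\sigma')\,L^S(s,\sigma\times(\tilde\sigma'\otimes\eta)),
\]
where the Euler factors at $S$ and at infinity are omitted.

We use the standard theory \cite{JS,JPSS,MW89,GS}. The Euler products and their logarithms converge absolutely for $\RE s>1$. The completed function $\Lambda(s,\sigma\times\tilde\sigma')$ is entire if $\sigma\neq\sigma'$, and otherwise has simple poles at $0$ and $1$ only. It is bounded at infinity in vertical strips.

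The same holds after twisting by $\eta$, and no pole occurs then, because $\sigma'\otimes\eta$ is ramified above $p$ while $\sigma$ is not. Moreover, $L(s,\sigma_v\times\tilde\sigma_v)$ has a pole at $0$ both for $v\mid\infty$ and for $v\mid p$. We conclude:
\begin{itemize}
\item $L_{\sigma,\sigma'}$ is entire if $\sigma\neq\sigma'$;
\item $L_{\sigma,\sigma}$ vanishes at $0$, and its only possible pole is a simple one at $1$, whose residue we call $r_\sigma$.
\end{itemize}

We extend the definition to formal sums $\Pi$ in the first variable, multiplicatively and compatibly with twists. The functional equation reads
\begin{equation}\label{eq:FE}
L_{\Pi,\sigma}(s)=\gamma_\infty(s,\Pi,\sigma)\prod_{v\in S}\gamma_v(s,\Pi,\sigma)\cdot L_{\tilde\Pi,\tilde\sigma}(1-s).
\end{equation}
Here $\gamma_v(s,\Pi,\sigma)\coloneqq\gamma(s,\Pi_v\times\tilde\sigma_v,\psi_v)\,\gamma(s,\Pi_v\times(\tilde\sigma_v\otimes\eta_v),\psi_v)$, and $\gamma_\infty\coloneqq\prod_{v\mid\infty}\gamma_v$. For $\tau=\sigma|\det|^u$, we put
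\[
L(\Pi,\tau)\coloneqq L_{\Pi,\sigma}(1-u).
\]
Thus $L(\sigma'|\det|^z,\sigma|\det|^u)=L_{\sigma',\sigma}(1+z-u)$.

The twist by $\eta$ is included for the sake of the next lemma. Put $g(s)\coloneqq(2\pi)^{2s-1}\Gamma(1-s)/\Gamma(s)$. For $\sigma\in\fC_0$ of degree $m$ with $\beta=\alpha_\sigma$, and for $\alpha\in\fh^*_\C$, define a meromorphic function of $s$ by
\[
\cG(s;\alpha,\sigma)\coloneqq\prod_{\iota\in\Sigma}\prod_{i=1}^n\prod_{j=1}^mg(s+\alpha_{\iota,i}-\beta_{\iota,j}).
\]
The lemma applies equally with a smaller degree in place of $n$.

\begin{lemma}\label{le:arch}
\begin{enumerate}
\item There is a fourth root of unity $\kappa$, depending only on $F$, such that $\gamma_\infty(s,\Pi,\sigma)=\kappa^{nm}\cG(s;\alpha_\Pi,\sigma)$.
\item For $\alpha\in\Omega_R$, the function $\cG$ is holomorphic on $\RE s\leq-R-1$. On each vertical strip in this half-plane, it is bounded by a fixed power of $\br\alpha\br\sigma\br s$. On such a strip, $\cG^{-1}=O_\delta(1)$ wherever all the numbers $\RE(s+\alpha_{\iota,i}-\beta_{\iota,j})$ have distance at least $\delta$ from $\Z$.
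\item For fixed $\sigma$ and $s_0$ with $\RE s_0\leq-R-2$, the function $\alpha\mapsto\cG(s_0;\alpha,\sigma)$ is an $R$-symbol.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $a-a'=k\in\Z_{\geq0}$, and put $w\coloneqq s+(a+a')/2$. The reflection formula gives
\begin{equation}\label{eq:pair}
g(s+a)g(s+a')=(-1)^k\Bigl((2\pi)^{2w-1}\frac{\Gamma(1-w+k/2)}{\Gamma(w+k/2)}\Bigr)^2.
\end{equation}

(1) Decompose the local parameter of $\Pi_v\times\tilde\sigma_v$ into irreducible representations $\rho$ of the Weil group, and compute $\gamma(s,\rho,\psi_v)\gamma(s,\rho\otimes\eta_v,\psi_v)$. At a real place, put $\epsilon\coloneqq\epsilon(\frac12,\mathrm{sgn},\psi_v)=\pm i$. There are three cases.
\begin{itemize}
\item For a character $z^a\bar z^{a'}$ or $z^{a'}\bar z^a$ at a complex place, the product is the right side of \eqref{eq:pair}.
\item For the representation induced from $z^a\bar z^{a'}$ at a real place, it is $\epsilon^2$ times the right side of \eqref{eq:pair}.
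\item For $|\cdot|^a$ or $\mathrm{sgn}\,|\cdot|^a$ at a real place, it is $\epsilon\,g(s+a)$, by the duplication formula.
\end{itemize}
The exponents that occur are the numbers $\alpha_{\iota,i}-\beta_{\iota,j}$. This proves (1).

(2) Take the product of the involutions for $\alpha\in\Omega_R$ and $\beta\in\Omega_{1/2}$. It groups the factors of $\cG$ into pairs as in \eqref{eq:pair} and single factors. A single factor is the expression in parentheses with $k=0$. In each case $|\RE(w-s)|\leq R+\frac12$, so $\RE w\leq-\frac12$ and the expression is holomorphic. With $y\coloneqq w+k/2$, we have
\[
\Bigl|\frac{\Gamma(1-w+k/2)}{\Gamma(w+k/2)}\Bigr|=\Bigl|\frac{\Gamma(y+1-2\RE w)}{\Gamma(y)}\Bigr|.
\]
On a strip, $\RE w$ is bounded and $\RE y\geq\RE w$. Both estimates follow from Stirling's formula.

(3) For $t\geq1$, put
\[
\cG_t(\alpha)\coloneqq\frac{\sqrt t}{i\sqrt\pi}\int_{(c)}\cG(s;\alpha,\sigma)e^{t(s-s_0)^2}ds,\qquad c\leq-\|\alpha\|-\|\beta\|.
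\]
On $\RE z\leq0$, the function $g(z)$ is holomorphic and $O(e^{|z|^{3/2}})$. So $\cG_t$ is independent of $c$, entire, $W$-invariant, and $O(e^{C\|\alpha\|^2})$.

For $\alpha\in\Omega_{R'}$, part (2) lets us move the line to $c=-R'-1$, which shows that $\cG_t$ has polynomial growth on $\Omega_{R'}$. Thus $\cG_t$ is a symbol by Lemma \ref{le:symbol}(3). For $\alpha\in\Omega_R$, move the line to $c=\RE s_0$. Then $\cG_t$ is a Gaussian average, and it tends to $\cG(s_0;\cdot,\sigma)$ locally uniformly as $t\to\infty$, with a uniform polynomial bound. Apply Lemma \ref{le:symbol}(2).
\end{proof}

\begin{lemma}\label{le:finite}
Let $v\in S$. For $\sigma\in\fC_0$ there are $U_v(s,\sigma)\in\fZ[q_v^{\pm s}]$ and $V_v(s,\sigma)\in1+q_v^s\fZ[q_v^s]$ whose quotient takes the value $\gamma_v(s,\Pi,\sigma)$ at every $\Pi\in\fB$. As $\sigma$ varies, they stay in a bounded subset of a finite dimensional space. Moreover, there is a left half-plane on each vertical strip of which $\gamma_v(s,\sigma',\sigma)^{\pm1}$ is bounded, uniformly in $\sigma,\sigma'\in\fC_0$.
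\end{lemma}

\begin{proof}
By multiplicativity \cite[Theorem 3.1]{JPSS}, $\gamma_v$ is the product of the factors
\[
\frac{\epsilon(s,\rho\times\tilde\rho',\psi_v)\,L(s,\rho\times\tilde\rho')^{-1}}{L(1-s,\tilde\rho\times\rho')^{-1}},
\]
where $\rho$ runs over the supercuspidal support of $\Pi_v$, and $\rho'$ over those of $\sigma_v$ and $\sigma_v\otimes\eta_v$. Let $U_v$ be the product of the numerators and $V_v$ that of the denominators. On each pair of Bernstein components, these are Laurent polynomials in $q_v^s$. Their coefficients are regular functions of the supports, and their extreme coefficients vanish nowhere.

Only finitely many components occur, and regular functions of the support of $\Pi_v$ come from $\fZ$ by \cite{Ber}. Finally, since $\sigma_v$ is unitary, its support stays in a compact set. All assertions follow.
\end{proof}

\subsection{Upper and lower bounds}

Put $L^*_{\sigma,\sigma'}(s)\coloneqq L_{\sigma,\sigma'}(s)$ if $\sigma\neq\sigma'$, and $L^*_{\sigma,\sigma}(s)\coloneqq(s-1)L_{\sigma,\sigma}(s)$. Polynomial lower bounds as in (2) below are due to Brumley \cite{Bru}. We include a short proof in the form we need, using the positivity argument of \cite{HL,Bru}.

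\begin{lemma}\label{le:bounds}
Let $\sigma,\sigma'\in\fC_0$, and put $Y\coloneqq\br\sigma\br{\sigma'}\br s$. The following hold with constants independent of $\sigma$ and $\sigma'$.
\begin{enumerate}
\item $|L^*_{\sigma,\sigma'}(s)|\leq Y^{O_R(1)}$ for $|\RE s|\leq R$.
\item $|L^*_{\sigma,\sigma'}(s)|\geq Y^{-O(1)}$ for $\RE s\geq1$. In particular, $|r_\sigma|\geq\br\sigma^{-O(1)}$.
\item There is $j_0$ such that, for every integer $j$ with $|j|\geq j_0$, we have $L_{\sigma,\sigma'}(s)^{-1}=O_j(1)$ on some line $\RE s=c_j$ with $c_j=c_j(\sigma,\sigma')\in[j,j+1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Satake parameters of members of $\fC_0$ have absolute value in $[q_v^{-1/2},q_v^{1/2}]$. So $L_{\sigma,\sigma'}^{\pm1}$ is uniformly bounded on $\RE s\geq3$. Part (1) follows from \eqref{eq:FE}, the last two lemmas, and the Phragm\'en--Lindel\"of principle. Part (3) follows from \eqref{eq:FE} and the same lemmas, since $c_j$ has to stay away from only boundedly many classes modulo $\Z$.

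For (2), first let $s=1+it$. Let $\mathcal D(w)$ be one of the two functions
\[
L_{\sigma,\sigma}(w),\qquad L_{\sigma,\sigma}(w)L_{\sigma',\sigma'}(w)L_{\sigma,\sigma'}(w+it)L_{\sigma',\sigma}(w-it).
\]
The coefficients of $\log\mathcal D$ have the form $k^{-1}(1+\eta(v)^k)|\cdot|^2$. So $\mathcal D(w)=\sum a_mm^{-w}$ with $a_m\geq0$ and $a_1=1$. Since $\mathcal D(0)=0$, shifting a contour to $\RE w=-\frac12$ gives
\[
e^{-1/X}\leq\sum_ma_me^{-m/X}=\sum_{\RE w=1}\Res_w\bigl(\mathcal D(w)\Gamma(w)X^w\bigr)+O\bigl(Y^{O(1)}X^{-1/2}\bigr).
\]
If $X$ is a large fixed power of $Y$, the sum of the residues is therefore at least $\frac14$ in absolute value.

The first choice of $\mathcal D$ gives the bound for $r_\sigma$. By (1) and Cauchy's estimate for the derivative, (2) follows when $\sigma=\sigma'$ and $|t|\leq Y^{-N_1}$, for a large constant $N_1$.

In the remaining cases use the second choice, and note that $L_{\sigma',\sigma}(1-it)=\overline{L_{\sigma,\sigma'}(1+it)}$. The pole at $w=1$ is at most double, and the last two factors of $\mathcal D$ are regular there. If $\sigma=\sigma'$, there are also simple poles at $1\pm it$, whose residues contain the factor $L_{\sigma,\sigma}(1\pm it)^2$. So every residue is $O(Y^{O(1)}|L_{\sigma,\sigma'}(1+it)|)$. This proves (2) on the line $\RE s=1$.

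The derivative bound extends (2) to $1\leq\RE s\leq x\coloneqq1+Y^{-N_2}$, for a large constant $N_2$. For $\RE s\geq x$, comparison of coefficients and (1) give
\[
|\log L_{\sigma,\sigma'}(s)|\leq\tfrac12\log L_{\sigma,\sigma}(x)+\tfrac12\log L_{\sigma',\sigma'}(x)=O(\log Y).\qedhere
\]
\end{proof}

\subsection{A partition of unity}

For $\tau=(\tau_1,\dots,\tau_r)\in\fC^r$ and $w\in\mathfrak S_r$, write $\tau_w\coloneqq(\tau_{w(1)},\dots,\tau_{w(r)})$.

\begin{proposition}\label{pr:unity}
For $1\leq r\leq n$, there is a function $\Theta_r\colon\fC^r\to\C$ that is entire in $(u_i)$, is bounded by a power of $\prod_i\br{\tau_i}$ on every tube, and satisfies
\[
\sum_{w\in\mathfrak S_r}\Theta_r(\tau_w)\prod_{i<j}L(\tau_{w(j)},\tau_{w(i)})=1
\]
whenever the $\tau_i$ are pairwise distinct.
\end{proposition}

\begin{proof}
Take $\Theta_1=1$, and assume $r\geq2$. Fix $\sigma_1,\dots,\sigma_r$, and put
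\[
C(\tau)\coloneqq\prod_{i<j}L^*_{\sigma_j,\sigma_i}(1+u_j-u_i),\qquad\lambda(u)\coloneqq\log\Bigl(\prod_i\br{\sigma_i}^2+\|u\|^2\Bigr).
\]
Regard $\mathbf C\coloneqq(C(\tau_w))_w$ as a vector of entire functions of $u\in\C^r$. If $w$ arranges the $\RE u_i$ in increasing order, then Lemma \ref{le:bounds}(2) bounds $C(\tau_w)$ from below. Together with Lemma \ref{le:bounds}(1), this gives
\[
\bigl|\log\|\mathbf C(u)\|\bigr|\leq f_0(\RE u)\lambda(u)
\]
for a locally bounded function $f_0\geq0$ on $\mathbb R^r$, independent of the $\sigma_i$.

Put $a\coloneqq\min(r,r!-1)$. Skoda's theorem \cite[Th\'eor\`eme 1]{Sko} implies the following. If $\varphi$ is plurisubharmonic on $\C^r$ and $\mathcal I\coloneqq\int\|\mathbf C\|^{-4a-2}e^{-\varphi}$ is finite, then there is a vector $\mathbf h=(h_w)_w$ of entire functions with
\[
\sum_wh_w(u)C(\tau_w)=1,\qquad\int\|\mathbf h\|^2\|\mathbf C\|^{-4a}e^{-\varphi}\leq2\mathcal I.
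\]

To construct $\varphi$, choose a smooth convex function $f_1\geq(4a+2)f_0+r+1$. Then choose a smooth function $f_2\geq0$ whose Hessian is at least $2\|\nabla f_1\|$ times the identity. Sufficiently fast growing convex functions of $\|x\|^2$ will do in both cases. Put
\[
\varphi(u)\coloneqq f_1(\RE u)\lambda(u)+f_2(\RE u).
\]
The function $\lambda$ is positive and plurisubharmonic, and $\|\nabla\lambda\|\leq1$. So the only possibly negative term in the Levi form of $\varphi$ is the cross term, which is at least $-\frac12\|\nabla f_1\|$. It is absorbed by the Levi form of $f_2$. Hence $\varphi$ is plurisubharmonic.

We have $\mathcal I\leq\int(1+\|u\|^2)^{-r-1}$, a bound independent of the $\sigma_i$. The mean value inequality on unit balls then gives $\|\mathbf h(u)\|\leq e^{O_R(\lambda(u))}$ for $\|\RE u\|\leq R$, uniformly in the $\sigma_i$.

Now regard the $h_w$ as functions on $\fC^r$, and average the identity $\sum_wh_w(\tau)C(\tau_w)=1$ over permutations of $\tau$. We get $\sum_wh(\tau_w)C(\tau_w)=1$, where $h(\tau)\coloneqq\frac1{r!}\sum_wh_w(\tau_{w^{-1}})$. It remains to take
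\[
\Theta_r(\tau)\coloneqq h(\tau)\prod_{i<j,\ \sigma_i=\sigma_j}(u_j-u_i).\qedhere
\]
\end{proof}

\section{Construction of multipliers}\label{s:5}

We realize $L(\Pi,\tau)$ as a family of symbols, remove from it the factors belonging to given summands of $\Pi$, and take residues. The last subsection proves Theorem \ref{th:main} and Corollary \ref{co:projector}.

\subsection{The $L$-function as a family}

For $v\notin S$, let $t_v$ denote the universal Satake parameter of $\GL_n(F_v)$, and $t_v(\sigma)$ that of $\sigma\in\fC_0$. The Satake isomorphism makes $\det(1-T\,t_v\otimes t_v(\sigma)^{-1})$ an element of $\fZ[T]$. Its coefficients are polynomials of bounded degree in the standard Hecke operators, so their norms $\|\cdot\|_R$ are at most $q_v^{O_R(1)}$, uniformly in $\sigma$. The same is true for the dual parameters.

Fix $v_0\notin S$. For $\tau=\sigma|\det|^u$, put
\[
D(\tau)\coloneqq\det\bigl(1-q_{v_0}^u\,t_{v_0}\otimes t_{v_0}(\sigma)^{-1}\bigr)\in\fZ.
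\]
As a polynomial in $q_{v_0}^u$, it has constant term $1$. Its leading coefficient is a unit whose inverse has bounded norms. So there is $c(R)$ such that $D(\tau)$ is invertible in $\fZ_R$ for $|\RE u|\geq c(R)$, with uniformly bounded inverse.

If $\sigma|\det|^z$ occurs in $\Pi$ with multiplicity $e$, then $D(\Pi;\tau)$ vanishes at $u=z$ to order at least $e$. Hence $D(\Pi;\tau)L(\Pi',\tau)$ is entire in $u$ for every subsum $\Pi'$ of $\Pi$. It has polynomial growth on vertical strips.

\begin{proposition}\label{pr:E}
There is a family $\bE$ on $\fC$ such that $\bE(\Pi;\tau)=D(\Pi;\tau)L(\Pi,\tau)$ for all $\Pi\in\fB$.
\end{proposition}

\begin{proof}
Enlarge $c(R)$ as needed. For $\RE u\leq-c(R)$, form the Euler product for $L_{\Pi,\sigma}(1-u)$ with the universal Satake parameters. It converges in $\fZ_R$ to an element $\bL^-(\tau)$ of bounded norm.

For $\RE u\geq c(R)$, the Euler product for $L_{\tilde\Pi,\tilde\sigma}(u)$ converges in the same way, to an element $\widetilde\bL(\tau)$. The elements $V_v(1-u,\sigma)$ of Lemma \ref{le:finite} are invertible in $\fZ_R$ there, with bounded inverses. For $\alpha\in\Omega_R$ and $\sigma$ of degree $m$, put
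\[
\bL^+(\alpha;\tau)\coloneqq\kappa^{nm}\cG(1-u;\alpha,\sigma)\prod_{v\in S}\frac{U_v(1-u,\sigma)}{V_v(1-u,\sigma)}\cdot\widetilde\bL(\tau).
\]
By Lemmas \ref{le:arch} and \ref{le:finite}, both $\bL^\pm$ are $R$-symbols, holomorphic in $u$. On each vertical strip of their half-planes, they are bounded by a power of $\br\alpha\br\tau$. They are compatible as $R$ varies. For given $\Pi$ and large $R$, both take the value $L(\Pi,\tau)$ at $\Pi$, by \eqref{eq:FE}.

Write $\tau'\coloneqq\sigma|\det|^{u'}$. For $\alpha\in\Omega_R$ and $c>\max(c(R),|\RE u|)$, define
\[
\bE(\alpha;\tau)\coloneqq\frac1{2\pi i}\int_{(c)}(D\bL^+)(\alpha;\tau')\frac{e^{(u'-u)^2}}{u'-u}du'-\frac1{2\pi i}\int_{(-c)}(D\bL^-)(\tau')\frac{e^{(u'-u)^2}}{u'-u}du'.
\]
Each integral is independent of $c$. So these elements of $\fZ_R$ are compatible as $R$ varies, and they define a family. Its value at $\Pi$ is given by Cauchy's formula for the entire function $u'\mapsto D(\Pi;\tau')L(\Pi,\tau')$.
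\end{proof}

\subsection{Division by $L$-functions}

The next lemma needs no information on the zeros of the divisor. It uses only the lines of Lemma \ref{le:bounds}(3).

\begin{lemma}\label{le:division}
Let $\Phi$ be a family on $\fC^k$, and let $i<k$. There is a family $Q$ on $\fC^k$ with the following property. Suppose that $\Pi\in\fB$, $\tau_1,\dots,\tau_{k-1}\in\fC$ and $\sigma_k\in\fC_0$ are such that
\[
u_k\longmapsto\Phi(\Pi;\tau_1,\dots,\tau_k)/L(\tau_i,\tau_k)
\]
is entire and has polynomial growth on vertical strips. Then this function equals $Q(\Pi;\tau_1,\dots,\tau_k)$.
\end{lemma}

\begin{proof}
Replace the coordinate $u_k$ by $s=1+u_i-u_k$, and define tubes in the new coordinates. This does not change the notion of a family. We display only the variable $s$, and write $L(s)\coloneqq L_{\sigma_i,\sigma_k}(s)$. Put
\[
Y\coloneqq\br\alpha\br s\prod_{l\leq k}\br{\sigma_l}\prod_{l<k}\br{u_l},\qquad
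\lambda\coloneqq\ell(\alpha)+\ell_1(s)+\sum_{l\leq k}\log\br{\sigma_l}+\sum_{l<k}\ell_1(u_l).
\]
Let $c_j$ be as in Lemma \ref{le:bounds}(3), and set $c_j\coloneqq c_{j_0}$ for $|j|<j_0$. By that lemma and \eqref{eq:log}, for each integer $m\geq1$ there is $N_m\geq1$ such that, on the $m$-tube,
\[
|\lambda-\log Y|\leq N_m,\qquad\|\Phi(s')/L(s')\|_m\leq(Y\br{s-s'})^{N_m}\quad\text{if $\RE s'=c_j$ and $|j|\leq m+1$}.
\]

Put $A_0\coloneqq0$ and $A_{\pm m}\coloneqq\pm(N_m\lambda+B_m)$, with real constants $B_m\geq N_m^2$ to be chosen. For $j,l\in\Z$ and $\RE s\neq c_j$, define
\[
H_{j,l}(s)\coloneqq\frac1{2\pi i}\int_{(c_j)}\frac{\Phi(s')}{L(s')}\,e^{(s-s')^2+A_l(s-s')}\frac{ds'}{s-s'},\qquad Q_j\coloneqq H_{j,j+1}-H_{j,j}.
\]
Here $A_l$ depends on $s$ but not on $s'$. The kernel defining $Q_j$ has no pole at $s'=s$. By \eqref{eq:log}, it lies in $\cM$ as a function of $\alpha$, and on every tube it is bounded by a power of $Y$ times a Gaussian in $\IM(s-s')$. So each $Q_j$ extends to a family.

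We now estimate $H_{j,l}$ on the $R$-tube, for $|j|\geq\max(R+3,j_0)$ and $l\in\{j,j+1\}$. Put $m\coloneqq|l|$, so that $m\geq R+2$. The sign of $\RE(s-s')$ is opposite to that of $l$, and $1\leq|\RE(s-s')|\leq2m+3$. Also,
\[
\RE A_m\geq N_m\log Y+B_m-N_m^2\geq0,\qquad|\IM A_m|\leq N_m^2.
\]
It follows that
\[
|e^{A_l(s-s')}|\leq Y^{-N_m}\,e^{N_m^2-B_m}\,e^{N_m^2|\IM(s-s')|}.
\]
The powers of $Y$ cancel, and we obtain $\|H_{j,l}\|_R\leq C_me^{-B_m}$, where $C_m$ depends only on $m$ and $N_m$. Choose $B_m$ so large that
\begin{equation}\label{eq:tail}
\|H_{j,l}\|_R\leq2^{-m}.
\end{equation}
On every tube, all but finitely many terms of $Q\coloneqq\sum_{j\in\Z}Q_j$ are controlled by \eqref{eq:tail}. Hence $Q$ is a family.

Finally, evaluate at data as in the statement, and call the quotient $\xi(s)$. Since $\xi$ is entire and has polynomial growth on strips, we may move the line in each $Q_j$ freely. For large $J$, move all lines to $c_J$. The sum telescopes:
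\[
\sum_{j=-J}^{J-1}Q_j=H_{J,J}-H_{J,-J}=\xi(s)+H_{J,J}-H_{-J,-J}.
\]
The second equality is the residue theorem at $s'=s$. By \eqref{eq:tail}, the right side tends to $\xi(s)$.
\end{proof}

\begin{corollary}\label{co:Ek}
For $1\leq k\leq n$, there is a family $\bE_k$ on $\fC^k$ such that
\[
\bE_k(\Pi;\tau_1,\dots,\tau_k)=D(\Pi;\tau_k)L(\Pi',\tau_k)
\]
whenever $\Pi=\tau_1\boxplus\cdots\boxplus\tau_{k-1}\boxplus\Pi'$ belongs to $\fB$. Here $\Pi'$ may be empty.
\end{corollary}

\begin{proof}
Start from $\bE(\alpha;\tau_k)$, and apply Lemma \ref{le:division} for $i=1,\dots,k-1$ in turn. At each step the quotient is $D(\Pi;\tau_k)$ times the $L$-function of a subsum of $\Pi$. So it is entire, with polynomial growth on vertical strips.
\end{proof}

\subsection{Residues}

\begin{proposition}\label{pr:residue}
Let $\Psi$ be a decreasing family on $\fC^k$, with $1\leq k\leq n$. There is a decreasing family $\partial\Psi$ on $\fC^{k-1}$ such that
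\[
(\partial\Psi)(\Pi;\tau_1,\dots,\tau_{k-1})=\sum_{\Pi'=\tau_k\boxplus\Pi''}\Psi(\Pi;\tau_1,\dots,\tau_k)\,L(\Pi'',\tau_k)
\]
whenever $\Pi=\tau_1\boxplus\cdots\boxplus\tau_{k-1}\boxplus\Pi'$ belongs to $\fB$ and has pairwise distinct summands.
\end{proposition}

\begin{proof}
On the $R$-tube, take $c\geq c(R)$ and define
\[
\partial\Psi\coloneqq\sum_{\sigma_k\in\fC_0}\frac1{2\pi i\,r_{\sigma_k}}\Bigl(\int_{(-c)}-\int_{(c)}\Bigr)\Psi\cdot\bE_k\cdot D(\tau_k)^{-1}\,du_k\in\fZ_R.
\]
Each integral is independent of $c$, so the definitions for different $R$ agree. By Lemma \ref{le:bounds}(2) and \eqref{eq:count}, the sums and integrals converge absolutely and give a decreasing family.

At the given data, the integrand is $\Psi\cdot L(\Pi',\tau_k)$ by Corollary \ref{co:Ek}. Its poles occur only where $\Pi'=\tau_k\boxplus\Pi''$. They are at most simple, with residue $-r_{\sigma_k}\Psi\cdot L(\Pi'',\tau_k)$. Take $c$ large and apply the residue theorem.
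\end{proof}

\subsection{Proof of results}

\begin{proof}[Proof of Theorem \ref{th:main}]
(1)$\Rightarrow$(2). For $\tau\in\fC^r$, put $\Pi_\tau\coloneqq\tau_1\boxplus\cdots\boxplus\tau_r$. If $\Pi_\tau\in\fB$, define
\[
\Psi_r(\alpha;\tau)\coloneqq\exp\bigl(-(\ell(\alpha)-\ell(\alpha_{\Pi_\tau}))^2\bigr)\,\phi(\Pi_\tau)\,\Theta_r(\tau).
\]
Otherwise put $\Psi_r(\alpha;\tau)\coloneqq0$. The distinction depends only on $\sigma_1,\dots,\sigma_r$.

By \eqref{eq:log}, the exponential lies in $\cM$ as a function of $\alpha$. On the $R$-tube, it is $O_{R,N}(\br\alpha^N\br{\alpha_{\Pi_\tau}}^{-N})$ for every $N$. Since $\br{\alpha_{\Pi_\tau}}\geq\max_i\br{\tau_i}$, the function $\Psi_r$ is a decreasing family. We obtain a symbol
\[
\mu\coloneqq\sum_{r=1}^n\partial^r\Psi_r.
\]

Let $\Pi\in\fB$ have $r$ summands, pairwise distinct. By Proposition \ref{pr:residue}, only tuples that form a subsum of $\Pi$ contribute to $\mu(\Pi)$. By the definition of the $\Psi$'s, such a tuple must have total degree $n$, so it is an ordering of $\Pi$. For these tuples the exponential equals $1$. Therefore
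\[
\mu(\Pi)=\phi(\Pi)\sum_{\tau\in\fC^r,\ \Pi_\tau=\Pi}\Theta_r(\tau)\prod_{i<j}L(\tau_j,\tau_i)=\phi(\Pi),
\]
by Proposition \ref{pr:unity}. By continuity, $\mu(\Pi)=\phi(\Pi)$ for all $\Pi\in\fB$. Proposition \ref{pr:action} now gives (2).

(2)$\Rightarrow$(1). Near any point, $\phi$ is a quotient of matrix coefficients of $I(\Pi)(\mu\star f)$ and $I(\Pi)(f)$, with nonvanishing denominator. So it is holomorphic. The multiplier is continuous by the closed graph theorem, since no nonzero element of $\hS_K$ annihilates $\hS_K$.

Suppose that $|\RE z_i|\leq R$ for all $i$, and use the Hilbert norm of the compact picture. Then $\|I(\Pi)(f)\|$ is bounded by a continuous seminorm of $f$ that depends only on $R$. Let $\varphi$ be a $K$-fixed unit vector in a lowest $K_\infty$-type. The highest weight of this type is $O_R(\br{\alpha_\Pi})$. For $X$ in the unit ball of the Lie algebra of $G_\infty$, we have
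\[
\|I(\Pi)(X)\varphi\|=O_R(\br{\alpha_\Pi}).
\]
Indeed, for imaginary $z_i$ this follows by writing the Laplacian in terms of the Casimir operators of $G_\infty$ and $K_\infty$. Changing the real parts adds an operator of norm $O_R(1)$.

Take $f=f_\varepsilon\otimes e_K$, where $f_\varepsilon$ is a standard approximate identity of width $\varepsilon=c_R\br{\alpha_\Pi}^{-1}$. For small $c_R$, we have $\|I(\Pi)(f)\varphi\|\geq\frac12$. Every seminorm of $f$ is bounded by a power of $\varepsilon^{-1}$. Hence
\[
|\phi(\Pi)|\leq2\|I(\Pi)(\mu\star f)\|\leq\br{\alpha_\Pi}^{O_R(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:projector}]
Each cuspidal datum that contributes to $L^2$ determines a connected component of $\fB$. Distinct data with central character $\omega$ determine distinct components. Apply Theorem \ref{th:main} to the characteristic function of the union of the components coming from $\mathfrak X$. For a datum in $\mathfrak X$, all the representations $I_s$ annihilate $\mu\star f-f$. For any other datum, they annihilate $\mu\star f$. The corollary follows from Lemma \ref{le:kill}(1).
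\end{proof}

\end{document}
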